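# THE DEPTH OF PLANAR RANDOM WALK HOLES AND LIOUVILLE QUANTUM GRAVITY

Claude

*Autonomous unpublished manuscript*

The *depth* of a hole of a planar random walk is the least number of edges of the walk that must be crossed to get from the hole to infinity. We prove that after $2n$ steps the deepest hole has depth $n^{\beta+o(1)}$, and that the same exponent gives the treewidth of the trace. The exponent $\beta$ is determined by the distance exponent of Liouville quantum gravity and satisfies $0.32<\beta\le 5/12$. We also find the exponent for the total area of the holes of any given depth. On the torus, we find the exponent for the least number of visited sites on a noncontractible cycle, at every multiple of the cover time.

**1. Introduction.** Let $S$ be simple random walk on $\mathbb Z^2$, linearly interpolated, and let $G_n$ be the plane graph of the sites and edges that it visits in $2n$ steps. The *holes* of the walk are the components of $\mathbb C\setminus S[0,2n]$. Two holes are *adjacent* if their boundaries share an edge. The *depth* of a hole is its distance from the unbounded hole in the resulting graph. We set

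$$\mathcal D_n=\text{the largest depth of a hole},\qquad \mathcal A_n(b)=\text{the total area of the holes of depth}\ge n^b .$$

We write $\operatorname{tw}(G_n)$ for the treewidth of $G_n$. Up to a constant factor, this is the side length of the largest square grid that is a minor of $G_n$ [19].

These quantities turn out to be governed by Liouville first passage percolation (LFPP). This is the metric $e^{\xi h_\rho}|dz|$, where $h_\rho$ is a Gaussian free field mollified at scale $\rho$. Its macroscopic distances are $\rho^{1-\xi Q(\xi)+o(1)}$ for an exponent $Q(\xi)>0$ [12]. If $d_\gamma$ is the dimension of $\gamma$-Liouville quantum gravity, then $Q(\gamma/d_\gamma)=2/\gamma+\gamma/2$ [11]. Put $H(\xi)=\xi Q(\xi)$, $H(0)=1$, and

$$V(\tau,x)=\inf_{\xi\ge0}\{\xi x+\tau H(\xi)\},\qquad \tau,x>0. \tag{1.1}$$

Let $\hat H$ be the largest convex function below $H$ on $[0,\infty)$, and let $\beta$ be the unique solution of

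$$\hat H(\beta)=2\beta. \tag{1.2}$$

THEOREM 1.1. *As $n\to\infty$,*

$$\frac{\log \mathcal D_n}{\log n}\xrightarrow{P}\beta\qquad\text{and}\qquad \frac{\log \operatorname{tw}(G_n)}{\log n}\xrightarrow{P}\beta .$$

*Moreover, $0.32<\beta\le\min\{5/12,\,2/d_2\}$.*

THEOREM 1.2. *For $0<b<\beta$, as $n\to\infty$,*

$$\frac{\log\mathcal A_n(b)}{\log n}\xrightarrow{P} f(b):=\sup\Big\{1-\frac{x^2}{4s}:\ 0<s<1,\ 0<x\le 2s,\ V(1-s,x)\ge 2b\Big\}.$$

The cover time of the torus $\mathbb Z_N^2$ is asymptotic to $\frac4\pi N^2\log^2N$ [10]. Run the walk on the torus for $[\frac{4\alpha}\pi N^2\log^2N]$ steps. Let $\mathcal C_N(\alpha)$ be the least number of visited sites on a noncontractible nearest-neighbor cycle.

THEOREM 1.3. *For every $\alpha>0$, as $N\to\infty$,*

$$\frac{\log \mathcal C_N(\alpha)}{\log N}\xrightarrow{P} g(\alpha):=\inf_{\xi\ge0}\{H(\xi)+2\xi\sqrt\alpha\}.$$

*In particular, $g(\alpha)\le \frac56+\sqrt{2\alpha/3}$. There is an $\alpha_c\in[\frac1{24},\frac12]$ such that $g(\alpha)<1$ if and only if $\alpha<\alpha_c$.*

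So at any fraction of the cover time below $1/24$, the trace has cuts of size polynomially smaller than $N$, although the walk has visited almost every site. The numbers $5/12$ and $1/24$ both come from the fact that the Brownian map has dimension $4$.

The number of holes of a given area was studied for Brownian motion by Mountford [18] and Le Gall [16], and for random walk by Beneš [6]. Questions about the way the holes fit together go back to Werner (see the open problems in [17]), and we recall the question of the diameter of the adjacency graph from lectures of Bishop.

The closest result we know is that of Dembo, Peres and Rosen [8]: the largest disk covered by the walk has radius $n^{1/4+o(1)}$. This gives the lower bound $n^{1/4+o(1)}$ for both quantities in Theorem 1.1. The diameter of the walk gives the upper bound $n^{1/2+o(1)}$. Theorem 1.1 shows that neither bound is sharp. Exceptional points of the walk have previously been related to the free field and to the Liouville *measure* [1, 14]. Our results concern the Liouville *metric*.

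The argument has four steps.

1. Replace the walk by Brownian motion. Attach to each disk a *level*, the suitably normalized square root of its occupation density. Over a limited range of scales, the level fluctuates like a free field.

2. Show that an estimate with polynomially small failure probability can be improved to one that holds in polynomially many disks at once.

3. Show that a disk at level $x$ can be crossed, at relative resolution $N^{-\tau}$, at cost $N^{V(\tau,x)+o(1)}$ or less. For this we follow an LFPP geodesic and use the domination of the trace by a level set of the free field [3, 20].

4. Prove the matching lower bound, which is the main point. No single value of $\xi$ gives it, since a path may use different strategies at different places and scales. We prove a recursion across scales that discretizes the Hamilton–Jacobi equation $\partial_\tau V=H(\partial_xV)$, and compare it with an explicit subsolution. Expression (1.1) is Hopf's formula for this equation [4], and the comparison is in the spirit of [5].

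Section 2 fixes notation and states the results that we quote. Section 3 carries out step 2, using excursion counts as in [9, 10]. Section 4 contains steps 3 and 4. The theorems are deduced in Section 5, and Section 6 discusses the values of the exponents. The Appendix puts the known LFPP estimates into the form we need.

**2. Definitions and tools.** Throughout, $N$ is a large parameter and

$$T=\log N,\qquad R=T^6 .$$

An event is *likely* if it fails with probability at most $N^{-c}$ for some $c>0$ and all large $N$. It is *overwhelming* if this holds for every $c>0$. Constants $K$ and $c$ may change from line to line and may depend on fixed parameters. They never depend on the center of a disk. We write $D(z,\rho)$ for the closed disk of center $z$ and radius $\rho$.

We use Kac's moment bound several times: an occupation time whose mean is at most $m$ from every starting point has $k$th moment at most $k!\,m^k$.

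2.1. *Crossings, rings and walls.* Let $A(z,\rho)=\{u:\rho/4<|u-z|<\rho/2\}$. A *crossing* of this annulus is a curve in its closure that joins the two boundary circles. A *ring* is a compact connected subset of $A(z,\rho)$ that separates them. Every point of the plane is within distance $\rho/(3\sqrt2)<\rho/4$ of the grid $(\rho/3)\mathbb Z^2$.

LEMMA 2.1. *If $|z-z'|=\rho/3$, every ring in $A(z,\rho)$ meets every ring in $A(z',\rho)$.*

PROOF. Add to each ring its bounded complementary components. If the rings were disjoint, the filled sets would be disjoint or nested. They intersect because $D(z,\rho/4)$ meets $D(z',\rho/4)$. They are not nested because $\rho/3+\rho/4>\rho/2$. □

Let $\mathcal X$ be a family of paths, $\Gamma$ a compact set and $\varepsilon>0$. An *$\varepsilon$-wall* for $\Gamma$ is a subpath $\omega$ of a member of $\mathcal X$ such that every path within uniform distance $\varepsilon$ of $\omega$ meets $\Gamma$. We say that $\Gamma$ *has $k$ walls in $U$* if $U$ contains at least $k$ $\varepsilon$-walls for $\Gamma$ at mutual distance at least $3\varepsilon$.

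The *cost* of $\Gamma$ is the least number of disks of radius $\varepsilon$ needed to cover the points of $\Gamma$ that lie within distance $\varepsilon$ of $\mathcal X$. We call $\varepsilon$ the *resolution*. Walls will give lower bounds and costs will give upper bounds.

2.2. *The distance exponent.* Let $\mathbf h$ be the whole-plane free field with zero average on the unit circle. Let $\mathbf h^*_\rho$ be its convolution with the heat kernel at time $\rho^2/2$. The LFPP length of a path is $\int e^{\xi \mathbf h^*_\rho}|dz|$.

THEOREM 2.1. 1. ([12], Propositions 1.1 and 4.1.) *Fix $\xi>0$ and an annulus. The infimal LFPP lengths of a path across it and of a path around it are both $\rho^{1-H(\xi)+o(1)}$ in probability as $\rho\to0$.*

2. ([11]; [13], Theorem 2.3.) *We have $H(1/\sqrt6)=5/6$, $Q(2/d_2)=2$ and*

$$\max\{0,1-\sqrt2\,\xi\}\le H(\xi)\le 3/2.$$

*Moreover, $H(\xi)\ge\frac34+\frac{\xi^2}2$ for $\xi\le1/\sqrt6$, and $H(\xi)\ge\frac{4+\sqrt{15}}6-\big(\sqrt{5/2}-1/\sqrt6\big)\xi$ for $\xi\ge1/\sqrt6$.*

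The function $V$ is finite and concave, hence continuous, on $(0,\infty)^2$. Replacing $H$ by $\hat H$ in (1.1) does not change $V$, because the two functions have the same affine minorants.

LEMMA 2.2. *Equation (1.2) has a unique solution. It satisfies the bounds in Theorem 1.1, and*

$$\sup_{0<s<1}V(1-s,2s)=2\beta .$$

PROOF. Since $\hat H$ is convex and bounded, it is nonincreasing. It is continuous, including at $0$, since $1-\sqrt2\,\xi\le\hat H(\xi)\le1$. So $\beta$ exists and is unique.

We have $\beta\le\max\{\xi,H(\xi)/2\}$ for every $\xi$. The choices $\xi=1/\sqrt6$ and $\xi=2/d_2$ give the upper bounds. The lower bounds in Theorem 2.1 imply $H(\xi)\ge0.897-0.803\,\xi$, so $\beta\ge0.897/2.803>0.32$.

Taking $\xi=\beta$ gives $V(1-s,2s)\le2\beta$. For the converse, let $-u\le 0$ be a subgradient of $\hat H$ at $\beta$. If $u>0$, equality holds at $s=u/(2+u)$. If $u=0$, then $V(1-s,2s)\ge2\beta(1-s)$, and we let $s\to0$. □

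2.3. *Brownian motion and the free field.* A *standard trip* to $D(z,\rho)$ is a Brownian motion started uniformly on $\partial D(z,\rho)$ and stopped on $\partial D(z,R\rho)$.

Let $h$ be the zero-boundary free field in $D(0,R)$. Its covariance is the Green function $G$, normalized so that $G(u,v)\sim\log(1/|u-v|)$. For $a>0$, let $\Xi_a$ be the Poisson process of Brownian excursions in $D(0,R)$, with intensity chosen so that the expected number of excursions hitting $D(0,1)$ is $a^2/(2\log R)$. From their hitting times on, these excursions are independent standard trips to $D(0,1)$. Let $\mu^a$ be the occupation measure of $\Xi_a$.

THEOREM 2.2 ([3], Sections 3 and 5; see also [2]). 1. *If $\varphi$ is a copy of $h$ independent of $\Xi_a$, then*

$$2\pi\mu^a+{:}\varphi^2{:}\ \overset{d}{=}\ a^2+2ah+{:}h^2{:},$$

*where the colons denote Wick squares.*

2. *There is a coupling of $\Xi_a$, $h$ and a compact connected set $\mathbb A$, the first passage set, with the following properties. The set $\mathbb A$ contains $\partial D(0,R)$ and all the excursions. Moreover $h+a=\nu+h^{\mathbb A}$, where $\nu$ is a nonnegative measure and, given $\mathbb A$, the field $h^{\mathbb A}$ is a zero-boundary free field in $D(0,R)\setminus\mathbb A$.*

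Let $B$ be planar Brownian motion and $\mu_t$ the occupation measure of $B[0,t]$.

THEOREM 2.3 ([9]). *Let $\theta$ be the exit time of $B$ from a fixed disk about the origin. Almost surely,*

$$\lim_{r\to0}\ \sup_u\frac{\mu_\theta(D(u,r))}{r^2\log^2r}=2.$$

*For $0<q<2$, the set of $u$ at which this ratio tends to $q$ almost surely has Hausdorff dimension $2-q$.*

Time $1$ lies between two such exit times, so the first assertion also holds for $\mu_1$.

Finally, we apply the strong approximation of [15] to the two diagonal coordinates of $S$, which are independent. This gives a coupling in which, with probability tending to one,

$$\sup_{t\le N}\big|B(t)-N^{-1}S(2N^2t)\big|\le T^2/N. \tag{2.1}$$

**3. Trips and levels.** In this section $D(z,\rho)$ is a disk and $X$ is one of the following processes:

- planar Brownian motion;
- Brownian motion on the unit torus, in which case we assume $R\rho<1/2$;
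- an infinite sequence of independent standard trips to $D(0,1)$, run one after another, in which case we assume that $D(z,R\rho)$ lies in the open unit disk.

Let $\sigma_0$ be the first time at which $|X-z|\ge R\rho$. For $k\ge1$, the $k$th *trip* to $D(z,\rho)$ begins at the first visit to that disk after $\sigma_{k-1}$. It ends at the next time $\sigma_k$ at which $|X-z|=R\rho$.

Writing $\mu_t$ for the occupation measure of $X[0,t]$, we define the *level* of the disk and the corresponding number of trips by

$$\lambda_t(z,\rho)=\frac{\sqrt{2\mu_t(D(z,\rho))}}{\rho T},\qquad M(x)=\Big\lceil\frac{x^2T^2}{2\log R}\Big\rceil .$$

LEMMA 3.1. *Fix $0<x_1<x<x_2$. The following events are overwhelming:*

(a) *$x_1<\lambda_{\sigma_{M(x)}}(z,\rho)<x_2$;*

(b) *for a given $w\in D(z,3\rho/4)$, the number of trips to $D(w,\rho/R^2)$ begun before $\sigma_{M(x)}$ lies between $M(x_1)$ and $M(x_2)$.*

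*All the trips counted in (b) end before $\sigma_{M(x)}$.*

PROOF. (a) By rotational symmetry, the times spent in $D(z,\rho)$ during successive trips are i.i.d. Their mean is $\rho^2\log R$. By Kac's bound they have exponential tails on that scale, as does the time spent in the disk before $\sigma_0$. Chernoff's bound gives a failure probability of at most $e^{-cT^2/\log R}$.

(b) Put $\rho'=\rho/R^2$. The last assertion holds because $D(w,R\rho')\subset D(z,\rho)$. Let $n_k$ be the number of small trips during the $k$th large trip, and $n_0$ the number before $\sigma_0$.

After a small trip, $X$ reaches $\partial D(z,R\rho)$ before making another with probability at least $\log R/\log(2R^3)\ge1/4$. So the $n_k$ have uniform conditional geometric tails.

Suppose the $k$th large trip starts at $y$. Its expected time in $D(w,\rho')$ is

$$\rho'^2\,G_{D(z,R\rho)}(y,w)=\rho'^2(\log R+O(1)).$$

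Each small trip contributes $\rho'^2\log R$ on average. By Wald's identity, the conditional mean of $n_k$ is $1+O(1/\log R)$. Chernoff's bound for martingales completes the proof. □

LEMMA 3.2. *Let $D(w_i,R\rho')$, $1\le i\le k$, be disjoint disks in $D(z,\rho)$, and let $M\le T^2$. Let $F$ be a property that $M$ independent standard trips have with probability $p$. For large $N$, the probability that the first $M$ trips to each of the $k$ disks $D(w_i,\rho')$ have property $F$ is at most $(2p)^k$.*

PROOF. An *attempt* at $w_i$ begins when $X$, coming from distance $R\rho'$, reaches distance $\sqrt R\rho'$ from $w_i$. It ends when $X$ is next at distance $R\rho'$. Attempts occupy disjoint time intervals, and every trip is the final part of an attempt.

Given the past, an attempt contains a trip with probability $1/2$. The $m$th Fourier coefficient of its hitting distribution on the inner circle has modulus

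$$\frac{\sinh(\frac m2\log R)}{\sinh(m\log R)}\le R^{-m/2}.$$

So, given the past and given that the attempt contains a trip, the law of that trip is at most $1+5T^{-3}$ times the standard law.

After $j$ attempts, let $u_j$ be the number of the $kM$ trips that have not yet been seen. Let $p_j$ be the probability that all $k$ disks would have property $F$ if the unseen trips were replaced by independent standard ones. Then $(1+5T^{-3})^{u_j}p_j$ is a nonnegative supermartingale. It eventually equals the indicator of the event in question, and its initial value is at most $(2p)^k$. □

We now name the two statements to be proved in Section 4. Let $\tau,x>0$ and $v\in\mathbb R$, and let $\mathcal X$ consist of $M(x)$ independent standard trips to $D(0,1)$.

- $\mathsf L(\tau,x,v)$: for every resolution $\varepsilon=N^{-\tau+o(1)}$, it is likely that every crossing of $A(0,1)$ has $N^v$ walls in $D(0,1)$.
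- $\mathsf U(\tau,x,v)$: for every resolution $\varepsilon=N^{-\tau+o(1)}$, it is likely that some ring in $A(0,1)$ has cost at most $N^v$.

PROPOSITION 3.1. *Let $\varepsilon=\rho N^{-\tau+o(1)}$, and take walls and costs with respect to $X[0,t]$.*

(a) *Suppose $\mathsf L(\tau,x,v)$ holds and $x'>x$. Then the following is overwhelming: for all $t$ with $\lambda_t(z,\rho)\ge x'$, every curve in $D(z,\rho/2)$ of diameter at least $\rho/4$ has $N^v$ walls in $D(z,\rho)$.*

(b) *Suppose $\mathsf U(\tau,x,v)$ holds and $0<x'<x$. Then the following is overwhelming: for all $t$ with $\lambda_t(z,\rho)\le x'$, some ring in $A(z,\rho)$ has cost at most $KR^4N^v$.*

PROOF. Put $\rho'=\rho/R^2$, and consider the at most $KR^4$ points of $(\rho'/3)\mathbb Z^2$ in $D(z,3\rho/4)$. Call such a point $w$ *bad* if the first $M(x)$ trips to $D(w,\rho')$, rescaled, fail the event in $\mathsf L$ (respectively $\mathsf U$) at resolution $\varepsilon/\rho'=N^{-\tau+o(1)}$.

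By Lemma 3.2, the probability that there are $k$ bad points at mutual distance more than $2R\rho'$ is at most $(2KR^4N^{-c})^k$. By fixing $k$ large, we make this smaller than any given power of $1/N$. Outside this event, all bad points lie in $k$ disks of radius $2\rho/R$. We add one more such disk centered at $X(0)$, and call the $k+1$ centers *exceptional*.

Apply Lemma 3.1 with a level strictly between $x$ and $x'$, to all the grid points. We may then assume that by time $t$ each small disk has received at least $M(x)$ complete trips in case (a), and at most $M(x)$ trips in case (b).

(a) For large $N$, a curve of diameter at least $\rho/4$ has a point at distance more than $3\rho/R$ from all exceptional centers. The nearest grid point $w$ is not bad, and the curve contains a crossing of $A(w,\rho')$. Walls for that crossing are walls for the curve.

(b) Some circle about $z$, with radius in $(0.3\rho,0.45\rho)$, stays at distance more than $3\rho/R$ from all exceptional centers. The grid points within $\rho'$ of this circle contain a nearest-neighbor cycle around $z$.

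If $w$ is on this cycle, then $w$ is not bad and $X(0)\notin D(w,R\rho')$. So $A(w,\rho')$ contains a ring of cost at most $N^v$ with respect to $X[0,t]$. By Lemma 2.1, the union of these rings is connected. Any curve crossing $A(z,\rho)$ meets the cycle, so it enters one of the disks $D(w,\rho'/4)$ and meets the corresponding ring. The union is therefore the required ring. □

**4. The cost of crossing a disk.** Let $s>0$ and $\rho=N^{-s+o(1)}$, and put $\mathcal G=(\rho/3)\mathbb Z^2\cap D(0,3/4)$. For $z\in\mathcal G$, a subscript $z$ on a field denotes its average over $D(z,\rho)$. For a compact set $\Gamma$, let

$$\ell_\xi(\Gamma)=\sum_{z\in\mathcal G:\ d(z,\Gamma)\le\rho/4}e^{\xi h_z}.$$

The following form of Theorem 2.1 is proved in the Appendix.

LEMMA 4.1. *For $\xi\ge0$ and $\delta>0$, it is likely that:*

(a) *$|h_z|\le3sT$ for all $z\in\mathcal G$;*

(b) *every crossing $\Gamma$ of $A(0,1)$ has $\ell_\xi(\Gamma)\ge N^{sH(\xi)-\delta}$;*

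(c) *some ring $\Gamma$ in $A(0,1)$ has $\ell_\xi(\Gamma)\le N^{sH(\xi)+\delta}$.*

4.1. *The upper bound.*

PROPOSITION 4.1. *$\mathsf U(\tau,x,v)$ holds whenever $v>V(\tau,x)$.*

PROOF. Choose $\xi\ge0$ and $\delta>0$ with $\xi(x+2\delta)+\tau H(\xi)+\delta<v$. Put $a=(x+\delta)T$ and $\rho=\varepsilon$. It is likely that $\Xi_a$ supplies at least $M(x)$ trips. So it suffices to find a ring of cost at most $N^v$ with respect to $\Xi_a$. We use the coupling in part 2 of Theorem 2.2.

Call $z\in\mathcal G$ *touched* if $D(z,2\varepsilon)$ meets $\mathbb A$. The components $U$ of $D(0,R)\setminus\mathbb A$ are simply connected, so Koebe's theorems give

$$G_U(u,u')\le K+\log^+\frac{d(u,\partial U)}{|u-u'|}.$$

Hence, given $\mathbb A$, the Gaussian variable $h^{\mathbb A}_z$ has variance at most $K$ at every touched $z$. Since $\nu\ge0$, a union bound shows that with overwhelming probability every touched $z$ has $h_z\ge-a-\delta T$.

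Take the ring $\Gamma$ of Lemma 4.1(c). Each of its points within $\varepsilon$ of an excursion is within $\varepsilon/4$ of a touched point. Its cost is therefore at most $e^{\xi(a+\delta T)}\ell_\xi(\Gamma)\le N^v$. □

4.2. *The lower bound.* We first observe that

$$\mathsf L(\tau,x,0)\text{ holds for all }\tau,x>0. \tag{4.1}$$

To see this, fix a smooth path in $A(0,1)$ that goes around the origin and closes a loop by crossing itself transversally. Every sufficiently close path, under any parametrization, separates the two boundary circles. By the support theorem, a standard trip has a subpath very close to this one with probability bounded below independently of $R$. For small $\varepsilon$, such a subpath is an $\varepsilon$-wall for every crossing. The probability that none of the $M(x)$ trips has one is at most $e^{-cM(x)}$.

The next lemma is the recursion across scales.

LEMMA 4.2. *There is an absolute constant $K_0\ge16$ with the following property. Let $\tau,x>0$, $0<s\le x/K_0$, $\xi\ge0$ and $v_0\in\mathbb R$. Suppose that $\mathsf L(\tau,y,v)$ holds whenever $|y-x|\le4s$ and $v<v_0+\xi(y-x)$. Then $\mathsf L(\tau+s,x,v)$ holds whenever*

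$$v<v_0+sH(\xi)-K_0\xi s^2/x .$$

PROOF. Fix $0<\delta<s/6$. Let $\rho=N^{-s}$, $\varepsilon=N^{-\tau-s+o(1)}$ and $a=(x-\delta)T$. Let $X$ be an infinite sequence of independent standard trips to $D(0,1)$, and let $t$ be the time at which the $M(x)$th trip ends. We realize the trips of $\Xi_a$ as an initial segment of this sequence. It is likely that there are at most $M(x)$ of them.

*Levels of the small disks.* By part 1 of Theorem 2.2, we can couple $X$ with fields $h$ and $\varphi$ so that, on this likely event,

$$T^2\lambda_t(z,\rho)^2\ge a^2+2ah_z+({:}h^2{:})_z-({:}\varphi^2{:})_z\qquad\text{for all }z\in\mathcal G .$$

The last two terms belong to the second Wiener chaos. Their variance is twice the average of $G^2$ over $D(z,\rho)^2$, which is at most $4s^2T^2$ for large $N$. By hypercontractivity, each exceeds $usT$ in modulus with probability at most $Ke^{-cu}$, with absolute constants.

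Since $\mathcal G$ has at most $KN^{2s}$ points, we take $u$ to be a large absolute multiple of $sT$. Together with Lemma 4.1(a), this shows that, for a suitable absolute $K_0$, it is likely that

$$T^2\lambda_t(z,\rho)^2\ge(a+h_z)^2-\tfrac14K_0s^2T^2\qquad\text{for all }z\in\mathcal G.$$

On the same event $a+h_z\ge xT/2$. With $r=K_0s^2/(2x)\le s/2$, we obtain

$$\lambda_t(z,\rho)\ge y_z:=x+h_z/T-r-\delta\qquad\text{for all }z\in\mathcal G. \tag{4.2}$$

*Walls in the small disks.* Let $y$ range over the finite set $\delta\mathbb Z\cap[x-4s,x+4s]$. For each such $y$ and each $z\in\mathcal G$, apply Proposition 3.1(a) to $D(z,\rho)$, with the levels $y$ and $y+\delta$ and the exponent $v_0+\xi(y-x)-\delta$. These events are overwhelming, so we may assume that they all occur. No independence from $h$ is needed.

For each $z$, use the largest $y$ with $y+\delta\le y_z$. Such a $y$ exists by Lemma 4.1(a), and $y\ge y_z-2\delta$. By (4.2), every crossing of $A(z,\rho)$ then has

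$$N^{v_0-\xi r-(3\xi+1)\delta}\,e^{\xi h_z}$$

walls in $D(z,\rho)$.

*Summation.* Let $\Gamma$ be a crossing of $A(0,1)$. It contains a crossing of $A(z,\rho)$ whenever $d(z,\Gamma)\le\rho/4$. Split $\mathcal G$ into its $81$ classes modulo $3\rho\mathbb Z^2$. Within one class the disks $D(z,\rho)$ are at mutual distance at least $\rho\ge3\varepsilon$, so their walls can be added. Choosing the best class, we find that $\Gamma$ has

$$\tfrac1{81}\,N^{v_0-\xi r-(3\xi+1)\delta}\,\ell_\xi(\Gamma)$$

walls in $D(0,1)$. Lemma 4.1(b) completes the proof, since $\delta$ is arbitrarily small. □

PROPOSITION 4.2. *$\mathsf L(\tau,x,v)$ holds whenever $v<V(\tau,x)$.*

PROOF. Fix $\tau_*,x_*>0$ and $0<\eta<x_*/3$. Choose $\xi_*$ large and then $\kappa>0$ small, so that

$$-\xi_*\eta+\tfrac32\tau_*+\kappa\xi_*^2\le0.$$

For $0\le\tau\le\tau_*$, define

$$W(\tau,x)=\min_{0\le\xi\le\xi_*}\big\{\xi(x-3\eta)+\tau\hat H(\xi)+\kappa\xi^2\big\}.$$

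Taking $\xi=0$ shows that $W(0,x)\le0$. Taking $\xi=\xi_*$ shows that $W(\tau,x)\le0$ for $x\le2\eta$.

Let $\xi$ be the minimizer at $(\tau,x)$. Since $\hat H$ is convex, the expression in braces at any other point $\xi'$ exceeds its minimum by at least $\kappa(\xi'-\xi)^2$. Since $(\xi'-\xi)u+\kappa(\xi'-\xi)^2\ge-u^2/(4\kappa)$, it follows that

$$W(\tau,x+u)\ge W(\tau,x)+\xi u-\frac{u^2}{4\kappa}. \tag{4.3}$$

Using the same $\xi$ as a competitor at time $\tau+s$, and $\hat H\le H$, we also get

$$W(\tau+s,x)\le W(\tau,x)+sH(\xi). \tag{4.4}$$

Let $J$ be a large integer, so that $s=\tau_*/(J+1)\le2\eta/K_0$. Put $K_1=4/\kappa+K_0\xi_*/(2\eta)$. We claim that for $0\le j\le J$ and all $x>0$,

$$\mathsf L\big((j+1)s,x,v\big)\text{ holds whenever }v<W(js,x)-jK_1s^2. \tag{4.5}$$

If $j=0$ or $x\le2\eta$, this follows from (4.1). Assume (4.5) for some $j<J$, let $x>2\eta$, and let $\xi$ be the minimizer at $(js,x)$. By (4.3), the hypothesis of Lemma 4.2 holds with $\tau=(j+1)s$ and

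$$v_0=W(js,x)-jK_1s^2-4s^2/\kappa.$$

The conclusion of that lemma and (4.4) give (4.5) for $j+1$.

Now take $j=J$ and let $J\to\infty$. The accumulated error $JK_1s^2$ tends to $0$. So $\mathsf L(\tau_*,x_*,v)$ holds for all $v<W(\tau_*,x_*)$. Finally, $W(\tau_*,x_*)\ge V(\tau_*,x_*-3\eta)$, and we let $\eta\to0$. □

**5. Main results.** Propositions 3.1, 4.1 and 4.2 and the continuity of $V$ give the following statement, from which all three theorems will follow.

PROPOSITION 5.1. *Let $X$ and $D(z,\rho)$ be as in Section 3. Fix $\tau,x,\delta>0$ and let $\varepsilon=\rho N^{-\tau+o(1)}$. With overwhelming probability, the following hold for $X[0,t]$, for all $t$:*

(a) *If $\lambda_t(z,\rho)\ge x$, every curve in $D(z,\rho/2)$ of diameter at least $\rho/4$ has $N^{V(\tau,x)-\delta}$ walls.*

(b) *If $\lambda_t(z,\rho)\le x$, some ring in $A(z,\rho)$ has cost at most $N^{V(\tau,x)+\delta}$.*

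In the rest of this section we rescale the lattice by $1/N$, work on the event (2.1), and take $\varepsilon=N^{-1+\delta}$ with $\delta>0$ small. Two facts follow from the definitions.

- If a curve has $k$ Brownian walls, then the walk meets it at $k$ points that are at least $N^\delta$ lattice units apart.
- If a set has Brownian cost $k$, then at most $KN^{2\delta}k$ visited sites and edges lie within two lattice units of it.

All assertions below hold with probability tending to one. For Theorems 1.1 and 1.2 we take $N=\sqrt n$, so that $S[0,2n]$ corresponds to $B[0,1]$. We may assume that both paths stay in $D(0,T/2)$.

PROOF OF THEOREM 1.1. Every vertex of $G_n$ lies on the boundary of a hole of depth at most $\mathcal D_n$, so $G_n$ is $(\mathcal D_n+1)$-outerplanar. A $k$-outerplanar graph has treewidth at most $3k-1$ [7]. Hence $\operatorname{tw}(G_n)\le3\mathcal D_n+2$. It remains to bound the treewidth from below and the depth from above.

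*Lower bound.* Fix $0<s<1$ and let $\rho=N^{-s}$. By Theorem 2.3, some lattice point $z\in D(0,T)$ has $\lambda_1(z,\rho)\ge2s-\delta$. Proposition 5.1(a) holds for all these lattice points simultaneously. So every curve in $D(z,\rho/2)$ of diameter at least $\rho/4$ has

$$k=N^{V(1-s-\delta,\,2s-\delta)-\delta}$$

walls.

Let $\Sigma$ be a lattice square centered at $z$, with side $\rho/2+O(1/N)$. Let $Z$ be a set of fewer than $k$ vertices. Then $G_n-Z$ contains a left-right crossing of $\Sigma$. Indeed, otherwise planar duality gives a top-bottom dual path that meets $G_n$ only at midpoints of edges incident to $Z$, and such a path cannot have $k$ walls. The same holds for top-bottom crossings.

Consider the connected subgraphs of $G_n\cap\Sigma$ that touch all four sides of $\Sigma$. We have shown that no set of fewer than $k$ vertices meets them all. By planarity, any two of them share a vertex. In any tree decomposition, the Helly property of subtrees then gives a bag that meets them all. Therefore $\operatorname{tw}(G_n)\ge k-1$. Let $\delta\to0$, optimize over $s$, and apply Lemma 2.2.

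*Upper bound.* Let $\delta=1/J$ with $J$ a large integer. For $1\le j\le J-2$, put $\rho_j=N^{-j\delta}$ and $s_j=(j+1)\delta$, so that $\varepsilon=\rho_jN^{-(1-s_j)}$. For $z\in(\rho_j/3)\mathbb Z^2\cap D(0,3T)$, let $x_{j,z}$ be the least positive multiple of $\delta$ that is at least $\lambda_1(z,\rho_j)$. By Theorem 2.3, $x_{j,z}\le2s_j$ for all $j$ and $z$. By Proposition 5.1(b) and Lemma 2.2, each $A(z,\rho_j)$ contains a ring of cost at most

$$N^{V(1-s_j,\,x_{j,z})+\delta}\le N^{2\beta+\delta}. \tag{5.1}$$

Let $u\in D(0,T/2)$ be the center of a lattice face, and let $z_j$ be the nearest point of $(\rho_j/3)\mathbb Z^2$. The *$j$th row* of $u$ is the union of the rings of scale $\rho_j$ centered at $z_j+i\rho_j/3$, for integers $0\le i\le6TN^\delta$. Each row is connected by Lemma 2.1.

For $j\ge2$, the $j$th row begins inside $D(z_{j-1},\rho_{j-1}/4)$ and ends outside $D(z_{j-1},\rho_{j-1}/2)$. So it meets the $(j-1)$st row. The first row leaves $D(0,T)$. We join $u$ to the last row by a segment of length at most $\rho_{J-2}$, which has cost at most $KN^\delta$.

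The closed lattice faces that meet the resulting connected set contain a self-avoiding dual path from $u$ to the unbounded hole. Counting the visited edges that this path crosses, we find that for large $N$

$$\text{depth of the hole containing }u\ \le\ N^{4\delta}\max\{1,\text{ largest cost of a ring in the rows of }u\}. \tag{5.2}$$

With (5.1), this gives $\mathcal D_n\le N^{2\beta+5\delta}$. □

PROOF OF THEOREM 1.2. Both $V(1-s,x)$ and $1-x^2/(4s)$ are concave in $(s,x)$. So $f$ is concave, and hence continuous, on $(0,\beta)$.

*Upper bound.* We keep the notation of the last proof. Suppose that $u$ lies in a hole of depth at least $N^{2b}$. By (5.1) and (5.2), $u$ is within $3TN^\delta\rho_j$ of a grid point $z$ such that $x=x_{j,z}$ satisfies

$$x\le2s_j\qquad\text{and}\qquad V(1-s_j,x)\ge2(b-3\delta).$$

From any starting point, the mean of $\mu_1(D(z,\rho_j))$ is at most $\rho_j^2(j\delta T+K)$. Kac's bound then gives, for fixed $x\le 2s_j$,

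$$\mathbb P(x_{j,z}=x)\le N^{-(x-\delta)^2/(2j\delta)+o(1)}\le N^{-x^2/(2s_j)+2\delta+o(1)}.$$

There are $N^{2j\delta+o(1)}$ grid points $z$, and each accounts for $N^{2+2\delta-2j\delta+o(1)}$ faces $u$. Summing over the finitely many pairs $(j,x)$ and using Markov's inequality, we get $\mathcal A_n(b)\le n^{f(b-3\delta)+3\delta}$.

*Lower bound.* By continuity of $f$ and $V$, it suffices to consider $(s,x)$ with $x<2s$ and $V(1-s,x)>2b$. Put $q=x^2/(2s^2)$ and $\rho=N^{-s}$.

By Theorem 2.3 and the countable stability of Hausdorff dimension, there is a set of dimension greater than $2-q-\delta$ on which $\mu_1(D(u,r))\ge(q-\delta)r^2\log^2r$ for all $r$ below some common $r_0>0$. Lower box dimension is at least Hausdorff dimension. So there are $\rho^{-(2-q-\delta)}$ lattice points $z$, at mutual distance at least $\rho$, with $\lambda_1(z,\rho)\ge x-K\delta$.

If $\delta$ is small, Proposition 5.1(a) shows that every curve from $D(z,\rho/4)$ to infinity meets the walk at $N^{2b}$ or more points. So all faces in $D(z,\rho/4)$ lie in holes of depth at least $n^b$. Hence

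$$\mathcal A_n(b)\ge c\,(\rho N)^2\rho^{-(2-q-\delta)}\ge c\,n^{1-x^2/(4s)-\delta}.\qquad\square$$

PROOF OF THEOREM 1.3. Project $B$ to the unit torus. The relevant time is $t=2\alpha T^2/\pi+O(N^{-2})$. Let $\rho=3/\lceil R^2\rceil$, so that $(\rho/3)\mathbb Z^2$ is a grid on the torus with $O(T^{24})$ points. We first show that all its points satisfy

$$|\lambda_t(z,\rho)-2\sqrt\alpha|\le\delta. \tag{5.3}$$

Let $k_z=\mathbf 1_{D(z,\rho)}/(\pi\rho^2)$, and let $\psi$ be the mean-zero solution of $\frac12\Delta\psi=1-k_z$. Then $|\psi|\le K\log R$, and

$$\psi(B(t))-\psi(B(0))+\int_0^t\big(k_z(B(r))-1\big)\,dr$$

is a martingale. By Kac's bound, its increments over unit times have $L^p$ norm at most $K_p\log R$. Burkholder's inequality gives

$$\Big\|\frac{\mu_t(D(z,\rho))}{\pi\rho^2t}-1\Big\|_p\le K_p\frac{\log R}{T}.$$

Taking $p=25$ and using a union bound proves (5.3).

Every noncontractible cycle contains a crossing of $A(z,\rho)$ for some grid point $z$. So Proposition 5.1(a) gives

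$$\mathcal C_N(\alpha)\ge N^{V(1-\delta,\,2\sqrt\alpha-\delta)-\delta}.$$

For the converse, take the rings of Proposition 5.1(b) along one horizontal line of the grid. By Lemma 2.1, their union lifts to a connected periodic subset of the plane. Consider the lattice sites whose closed centered squares, of side one lattice unit, meet this set. They contain a path from a site to its translate by one period, so their projection contains a noncontractible cycle. Hence

$$\mathcal C_N(\alpha)\le KR^2N^{V(1-\delta,\,2\sqrt\alpha+\delta)+3\delta}.$$

Letting $\delta\to0$ gives the limit $V(1,2\sqrt\alpha)=g(\alpha)$.

The explicit bound on $g$ comes from $\xi=1/\sqrt6$. Finally, $g(\alpha)=1$ exactly when

$$2\sqrt\alpha\ge m:=\sup_{\xi>0}\frac{1-H(\xi)}\xi.$$

Theorem 2.1 gives $1/\sqrt6\le m\le\sqrt2$, so $\alpha_c=m^2/4$ lies in $[\frac1{24},\frac12]$. □

**6. The values of the exponents.** Our formulas are exact, but they do not give numerical values, because no formula for $Q$ is known. This cannot be avoided. By Legendre duality,

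$$\hat H(\xi)=\sup_{\alpha>0}\{g(\alpha)-2\xi\sqrt\alpha\}.$$

So finding the size of the minimal cuts of simple random walk on the torus is equivalent to finding the convex envelope of $\xi Q(\xi)$.

The formula $d_\gamma=2+\gamma^2/2+\gamma/\sqrt6$, put forward as a guess in [11], corresponds to $H(\xi)=1-\xi/\sqrt6$. If this line were merely a lower bound for $H$, our theorems would give $\alpha_c=1/24$ and $0.4152\le\beta\le0.4167$. We have not proved such a bound. For comparison, $0.4135\le2/d_2\le0.4189$ [13].

QUESTION. *Is $\beta=2/d_2$? Equivalently, does the graph of $\xi Q(\xi)$ have a supporting line from below at the critical value $\xi=2/d_2$?*

A positive answer would identify the dimension of critical Liouville quantum gravity with the limit in probability of $2\log n/\log\operatorname{tw}(G_n)$.

## APPENDIX: FROM LFPP LENGTHS TO SUMS OVER DISKS

We prove Lemma 4.1. The variables $h_z$ have variance $sT+o(T)$, and there are $N^{2s+o(1)}$ of them. So (a) follows from a union bound. Parts (b) and (c) are immediate for $\xi=0$, and we assume $\xi>0$.

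*Comparison of the fields.* By the Markov property, we may couple the fields so that $\mathbf h-h$ is harmonic in $D(0,R)$. Its value at the origin is Gaussian with variance $\log R$, and its oscillation on $D(0,R/2)$ is tight by scaling.

Modulo constants, $\mathbf h$ is invariant under translations and dilations. So the law of $\sup_{u\in D(z,\rho)}|\mathbf h^*_\rho(u)-\mathbf h_z|$ depends on neither $z$ nor $\rho$. It has a Gaussian tail, being the supremum of the modulus of a continuous Gaussian field on a compact set. A union bound now gives

$$\max_{z\in\mathcal G}\ \sup_{u\in D(z,\rho)}|\mathbf h^*_\rho(u)-h_z|=o(T)\quad\text{in probability}. \tag{A.1}$$

*Comparison of the lengths.* Let $\Gamma$ be a crossing of $A(0,1)$. The disks $D(z,\rho/4)$, $z\in\mathcal G$, that meet $\Gamma$ also cover it. Their union therefore contains a polygonal path across the annulus that uses at most one segment from each disk. By (A.1), this path has LFPP length at most $\rho N^{o(1)}\ell_\xi(\Gamma)$, uniformly in $\Gamma$.

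Conversely, a path $\Gamma$ around $A(0,1)$ is a ring. It has Euclidean length at least $\rho/2$ in $D(z,\rho)$ whenever $d(z,\Gamma)\le\rho/4$, and these disks have bounded overlap. So $\ell_\xi(\Gamma)$ is at most $\rho^{-1}N^{o(1)}$ times its LFPP length.

By Theorem 2.1, (b) and (c) thus hold with probability tending to one, for every $\delta>0$.

*Concentration.* Let $F$ be the logarithm of the minimum of $\ell_\xi$, taken over either crossings or rings. Then $F$ is a $\xi$-Lipschitz function of the Gaussian vector $(h_z)_{z\in\mathcal G}$ in the supremum norm. The coordinates have variance at most $2sT$, so Gaussian concentration gives

$$\mathbb P\big(|F-\operatorname{med}F|>\delta T/2\big)\le2\exp\Big\{-\frac{\delta^2T}{16\,\xi^2s}\Big\}.$$

The previous step, applied with $\delta/2$, bounds the medians. Hence (b) and (c) are likely. □

## REFERENCES

[1] Abe, Y. and Biskup, M. (2022). Exceptional points of two-dimensional random walks at multiples of the cover time. *Probab. Theory Related Fields* **183**.

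[2] Aru, J., Lupu, T. and Sepúlveda, A. (2020). First passage sets of the 2D continuum Gaussian free field. *Probab. Theory Related Fields* **176**.

[3] Aru, J., Lupu, T. and Sepúlveda, A. (2020). The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. *Comm. Math. Phys.* **375**. arXiv:1805.09204.

[4] Bardi, M. and Evans, L. C. (1984). On Hopf's formulas for solutions of Hamilton–Jacobi equations. *Nonlinear Anal.* **8**.

[5] Barles, G. and Souganidis, P. E. (1991). Convergence of approximation schemes for fully nonlinear second order equations. *Asymptotic Anal.* **4**.

[6] Beneš, C. (2008). Counting planar random walk holes. *Ann. Probab.* **36** 91–126.

[7] Bodlaender, H. L. (1998). A partial $k$-arboretum of graphs with bounded treewidth. *Theoret. Comput. Sci.* **209**.

[8] Dembo, A., Peres, Y. and Rosen, J. (2007). How large a disc is covered by a random walk in $n$ steps? *Ann. Probab.* **35** 577–601.

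[9] Dembo, A., Peres, Y., Rosen, J. and Zeitouni, O. (2001). Thick points for planar Brownian motion and the Erdős–Taylor conjecture on random walk. *Acta Math.* **186**.

[10] Dembo, A., Peres, Y., Rosen, J. and Zeitouni, O. (2004). Cover times for Brownian motion and random walks in two dimensions. *Ann. of Math.* **160**.

[11] Ding, J. and Gwynne, E. (2020). The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. *Comm. Math. Phys.* **374**. arXiv:1807.01072.

[12] Ding, J. and Gwynne, E. (2023). Tightness of supercritical Liouville first passage percolation. *J. Eur. Math. Soc.* **25**. arXiv:2005.13576.

[13] Gwynne, E. and Pfeffer, J. (2019). Bounds for distances and geodesic dimension in Liouville first passage percolation. *Electron. Commun. Probab.* **24**. arXiv:1903.09561.

[14] Jego, A. (2020). Thick points of random walk and the Gaussian free field. *Electron. J. Probab.* **25**.

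[15] Komlós, J., Major, P. and Tusnády, G. (1976). An approximation of partial sums of independent RV's, and the sample DF. II. *Z. Wahrsch. Verw. Gebiete* **34**.

[16] Le Gall, J.-F. (1991). On the connected components of the complement of a two-dimensional Brownian path. In *Random Walks, Brownian Motion, and Interacting Particle Systems*. Birkhäuser, Boston.

[17] Mörters, P. and Peres, Y. (2010). *Brownian Motion*. Cambridge Univ. Press.

[18] Mountford, T. S. (1989). On the asymptotic number of small components created by planar Brownian motion. *Stochastics Stochastics Rep.* **28**.

[19] Robertson, N., Seymour, P. and Thomas, R. (1994). Quickly excluding a planar graph. *J. Combin. Theory Ser. B* **62**.

[20] Zhai, A. (2018). Exponential concentration of cover times. *Electron. J. Probab.* **23**.
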